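\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\E{\mathbb E}\def\G{\mathbb G}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cT{\mathcal T}\def\cW{\mathcal W}\def\cZ{\mathcal Z}
\def\e{\varepsilon}\def\orb{\chi_{\mathrm{orb}}}\def\oh{\mathrm{oh}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Free Mutual Information Beyond Two Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Free mutual information $i^*$ and negative orbital free entropy $-\orb$ are known to agree for two projections. We prove that $i^*\le-\orb$ always holds, and that two projections are the only nontrivial case of equality. For every other choice of non-scalar marginals admitting microstates, there are joint laws with $0<-\orb<\infty$ for which the ratio $i^*/(-\orb)$ is arbitrarily small. In particular, the Unification Conjecture for free mutual information fails, even up to a constant factor, for three projections of any prescribed traces in $(0,1)$ and for two semicircular operators.
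\end{abstract}

\tableofcontents

\section{Introduction}

Fix $n$ subspaces of $\C^N$ and rotate them by unitaries $U_1,\dots,U_n$. A probability measure $\mu=h\gamma$ on $U(N)^n$, where $\gamma$ is Haar measure, then describes a random relative position of the subspaces. Its distance from uniform position is measured by the entropy $\Ent(\mu)=\int h\log h\,d\gamma$. This number can also be computed dynamically. If $\mu_t$ is the evolution of $\mu$ under Brownian motion and $I(\mu)=\int|\nabla h|^2h^{-1}d\gamma$ is the Fisher information, then
\begin{equation}\label{eq:debruijn}
\Ent(\mu)=\frac12\int_0^\infty I(\mu_t)\,dt.
\end{equation}

Each side of \eqref{eq:debruijn} has a counterpart in free probability. The left side becomes $-\orb$, where $\orb$ is the orbital free entropy \cite{HMU,U1}, also written $\chi_{\mathrm{proj}}$ for projections. The right side becomes Voiculescu's free mutual information $i^*$ \cite{V}. The Unification Conjecture in this setting asserts that $i^*=-\orb$ whenever the entropy is finite. For two self-adjoint operators of finite free entropy it reads
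\begin{equation}\label{eq:conj}
i^*(W^*(x),W^*(y))=\chi(x)+\chi(y)-\chi(x,y),
\end{equation}
which is the basic case of \cite[Conjecture 4.1]{CK}.

Following a heuristic of Hiai and Ueda \cite{HU}, Collins and Kemp \cite{CK} proved $i^*=-\orb$ for two projections of trace $\frac12$. Izumi and Ueda \cite{IU} gave another proof, and Hamdi \cite{H1,H2} removed the restriction on the traces. Ueda's recent paper \cite{U3} records two projections as the only solved case, and asks whether the two quantities are proportional in general. We show that one inequality always holds, and that the other fails for all remaining marginals.

\begin{theorem}\label{thm:ineq}
For all finite self-adjoint tuples $X_1,\dots,X_n$ in a tracial von Neumann algebra,
\[ i^*(W^*(X_1),\dots,W^*(X_n))\le-\orb(X_1,\dots,X_n). \]
\end{theorem}

\begin{theorem}\label{thm:main}
Let $n\ge2$. Prescribe the individual laws of finite self-adjoint tuples $X_1,\dots,X_n$, each admitting matricial microstates, with $A_i=W^*(X_i)\ne\C$. Exclude the case $n=2$, $\dim A_1=\dim A_2=2$. Then for every $\e>0$ there is a joint law with these marginals such that
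\[ 0<-\orb(X_1,\dots,X_n)<\infty\quad\text{and}\quad i^*(A_1,\dots,A_n)\le-\e\,\orb(X_1,\dots,X_n). \]
\end{theorem}

The excluded case is exactly that of Hamdi's theorem. The microstates hypothesis is necessary, since without it $\orb=-\infty$. Thus the range of validity of the identity is completely determined.

\begin{corollary}\label{cor:main}
Let $\e>0$.
\begin{itemize}
\item[(1)] For every $n\ge3$ and $\alpha_1,\dots,\alpha_n\in(0,1)$, there are projections $p_i$ of trace $\alpha_i$ in a $\mathrm{II}_1$-factor with $0<-\chi_{\mathrm{proj}}(p_1,\dots,p_n)<\infty$ and $i^*\le-\e\chi_{\mathrm{proj}}$.
\item[(2)] Given two compactly supported laws of finite free entropy, there are self-adjoint $x,y$ with these laws in a $\mathrm{II}_1$-factor for which the right side of \eqref{eq:conj} is finite and positive, and the left side is at most $\e$ times the right side.
\end{itemize}
\end{corollary}

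\begin{remark}
Theorem \ref{thm:ineq} is the analogue of the inequality $\chi\le\chi^*$ of Biane, Capitaine and Guionnet \cite{BCG}. Its proof adapts the argument of Jekel and Pi \cite{JP} to the unitary group. Since $\chi(X,Y)\le\orb(X,Y)+\chi(X)+\chi(Y)$ \cite{U1}, it gives the inequality ``$\le$'' in \cite[Conjecture 4.1]{CK} for tuples of any length. The inequality of \cite{U1} can be strict for non-hyperfinite tuples \cite{U2}, which is why we state the results in terms of $\orb$.
\end{remark}

\begin{remark}
The closest negative result concerns the other unification problem. OpenAI \cite{O} recently found tuples with $-\infty<\chi<\chi^*$, and Jekel \cite{J} analyzed a variant. These examples use semicircular perturbations and a large number of variables, more than $10^{15}$ in \cite{J}. Our proof shares their outline: free Fisher information is bounded by a convergent series, while microstates are shown to contain an improbable hidden structure. Here there is no large parameter, since the marginals and their number are prescribed. We therefore locate an exact threshold along the liberation flow, and this is also what makes the ratio tend to zero.
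\end{remark}

The counterexample starts from algebras that are free except on a central summand of small trace $\rho$, where they act through a carefully chosen non-amenable representation. We run the liberation process and find a critical time $t_*$. After $t_*$, the free Fisher information is $O(\rho^2)$. Before $t_*$, the hidden representation can be recovered from the liberated algebras, and this forces $-\orb\ge c\rho$ with $c$ \emph{independent of the time}. Just before $t_*$, therefore, $i^*$ is a small multiple of $\rho$ and $-\orb$ is not.

The rest of this section collects background. Section \ref{sec:flow} proves Theorem \ref{thm:ineq} and some general estimates. Section \ref{sec:rep} constructs the representation, and Section \ref{sec:model} studies the two sides of the critical time. Section \ref{sec:final} proves Theorem \ref{thm:main}.

\subsection{Liberation and Free Mutual Information}

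Von Neumann algebras carry faithful normal tracial states, subalgebras are unital, and $\E_B$ is the trace-preserving expectation onto $B$. Given subalgebras $A_1,\dots,A_n$, let $\cN$ be the von Neumann algebra they generate and $\cA$ their algebraic free product. Let $\delta_i:\cA\to\cA\otimes\cA$ be the derivation with $\delta_ia=a\otimes1-1\otimes a$ on $A_i$ and $\delta_i=0$ on the other algebras. The \emph{liberation gradient} $j_i\in L^2(\cN)$ is defined by
\begin{equation}\label{eq:grad}
\tau(j_if)=\tau\otimes\tau(\delta_if),\qquad f\in\cA.
\end{equation}
Put $\varphi^*=\sum_i\|j_i\|_2^2$, or $\infty$ if some $j_i$ does not exist.

By Kaplansky's theorem it suffices to test \eqref{eq:grad} on generating $*$-subalgebras, and $j_i$ depends only on the pair $(A_i,\bigvee_{k\ne i}A_k)$. On passing to subalgebras of the $A_i$, the gradients are replaced by their conditional expectations. Since $\sum_i\delta_if=f\otimes1-1\otimes f$, each gradient is minus the sum of the others.

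Let $u_1(t),\dots,u_n(t)$ be free unitary Brownian motions \cite{B}, free from each other and from $\cN$. Recall that $\tau(u_i(t))=e^{-t/2}$. We write $\tau$ also for the joint law of $(A_i)$, and $\tau_t$ for that of $(u_i(t)A_iu_i(t)^*)$. Then $(\tau_s)_t=\tau_{s+t}$, and by definition \cite{V}
\[ i^*(\tau)=\frac12\int_0^\infty\varphi^*(\tau_t)\,dt. \]
For $n=2$ this agrees with the definition in \cite{CK}: using both gradients doubles the integrand, and rotating both algebras doubles the speed.

\subsection{Orbital Free Entropy}

For tuples $\xi=(\xi_1,\dots,\xi_n)$ of self-adjoint $N\times N$ matrices, let $\Gamma(\xi;m,\delta)$ be the set of $U\in U(N)^n$ such that the moments of $(U_i\xi_iU_i^*)_i$ of degree at most $m$ are within $\delta$ of those of $(X_i)_i$. Then
\[ \orb(X_1,\dots,X_n)=\inf_{m,\delta}\ \limsup_{N\to\infty}\ N^{-2}\log\sup_\xi\gamma(\Gamma(\xi;m,\delta)), \]
where the matrices are subject to any fixed, sufficiently large norm bound. We use the following facts from \cite{HMU,U1}.
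\begin{itemize}
\item $\orb$ depends only on the algebras $W^*(X_i)$. It does not decrease when they are replaced by subalgebras or when some are omitted.
\item If each $W^*(X_i)$ is hyperfinite, the supremum may be replaced by any one bounded sequence $\xi^N$ with $\xi^N_i\to X_i$ in law for each $i$. In particular $\orb=\chi_{\mathrm{proj}}$ for projections.
\item For single self-adjoint operators, $\chi(x,y)=\orb(x,y)+\chi(x)+\chi(y)$.
\end{itemize}

\subsection{Random Unitaries and the Operator Hilbert Space Norm}\label{sec:tools}

We write $\tr$ for the normalized trace and $\|\cdot\|_{HS}$ for the unnormalized Hilbert--Schmidt norm. Give $U(N)$ the metric $N\Tr(Y^*Y)$. Brownian motion, with generator $\frac12\Delta$, converges to free unitary Brownian motion \cite{B}. Hence, by asymptotic freeness, if bounded tuples $(U_i\xi_i^NU_i^*)$ converge in probability to the law $\tau$ under $\mu^N$, then they converge in probability to $\tau_t$ under $\mu_t^N$. We need three further results.
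\begin{itemize}
\item[(R1)] Since the Ricci curvature is nonnegative, $\Ent(\mu_t)\le W_2(\mu,\gamma)^2/(2t)$, where $W_2$ is the Wasserstein distance \cite{BGL}.
\item[(R2)] A function on $U(N)^n$ that is $L$-Lipschitz for $\|\cdot\|_{HS}$ deviates from its median by $s$ with probability at most $2e^{-cNs^2/L^2}$, where $c>0$ is absolute \cite{MM}.
\item[(R3)] Let $V$ be a fixed number of independent Haar unitary matrices, and $v$ a tuple of free Haar unitaries. Then $\mathbb P(\|P(V)\|>2\|P(v)\|)\to0$, uniformly over $*$-polynomials $P$ of bounded degree with matrix coefficients of size at most $N$. See \cite[Theorem 1.5]{CGV} and the earlier work \cite{BC}.
\end{itemize}

For a finite family of operators put $\|(x_w)\|_\oh=\|\sum_wx_w\otimes\overline{x_w}\|_{\min}^{1/2}$. Its square is the norm of $y\mapsto\sum x_wyx_w^*$ on Hilbert--Schmidt operators. This is the norm of Pisier's space $OH$ \cite{P}, and it equals the $\ell^2$ norm for scalars. It is invariant under adjoints and does not increase when terms are deleted. It satisfies $\|(x_vy_w)_{v,w}\|_\oh\le\|(x_v)\|_\oh\|(y_w)\|_\oh$ and $\|(Tx_w)\|_\oh\le\|T\|_{cb}\|(x_w)\|_\oh$.

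\section{The Flow of Information and Entropy}\label{sec:flow}

\subsection{Free Extensions and Decay}

The next two lemmas rest on Voiculescu's calculus of liberation gradients \cite{V}. We include proofs for $n$ algebras.

\begin{lemma}\label{lem:ext}
Suppose $\tilde A_1\supset A_1$ is free from $\cN$ with amalgamation over $A_1$. Then $(\tilde A_1,A_2,\dots,A_n)$ and $(A_1,\dots,A_n)$ have the same gradients, and the same $\varphi^*$ at every time of the liberation process.
\end{lemma}

\begin{proof}
If the larger tuple has gradients, so does the smaller. Conversely, let $j_i$, $i\ne1$, be a gradient of the smaller tuple. The larger free product is spanned by $\cA$ and the words $f=x_0c_1x_1\cdots c_mx_m$, where $m\ge1$, $c_k\in\tilde A_1\ominus A_1$, $x_k\in\cA$, and $\E_{A_1}x_k=0$ for $0<k<m$. Such words satisfy $\E_\cN f=0$, so $\tau(j_if)=0$. Every elementary tensor in $\delta_if$ has a factor of the same form, so $\tau\otimes\tau(\delta_if)=0$. Thus $j_i$ is unchanged, and so is $j_1=-\sum_{i\ne1}j_i$.

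Finally, $\tilde A_1$ is free over $A_1$ from $\cN\vee W^*(u_1(t),\dots,u_n(t))$. Conjugating by $u_1(t)$ shows that the hypothesis persists at time $t$.
\end{proof}

\begin{lemma}\label{lem:decay}
We have $\varphi^*(\tau_t)\le e^{-t/2}\varphi^*(\tau)$. Consequently $i^*(\tau)\le\varphi^*(\tau)$.
\end{lemma}

\begin{proof}
Assume $\varphi^*(\tau)<\infty$, and let $u=u_1(t)$. Let $j_i'$ be the gradients of $(uA_1u^*,A_2,\dots,A_n)$, and $\cN'$ the algebra this tuple generates. Lemma \ref{lem:ext}, with $\tilde A_1=A_1\vee W^*(u)$, gives $j_i'=\E_{\cN'}j_i$. Adjoining $u$ to $\bigvee_{k\ge2}A_k$ instead, and conjugating, gives $j_1'=\E_{\cN'}(uj_1u^*)$. Since $\tau(j_1)=0$, freeness yields
\[ \|j_1'\|_2^2\le\tfrac14\|j_1+uj_1u^*\|_2^2=\tfrac12(1+e^{-t})\|j_1\|_2^2. \]
Rotating the algebras one at a time gives $\varphi^*(\tau_t)\le\frac12(1+e^{-t})\varphi^*(\tau)$. Apply this $m$ times with step $t/m$, and let $m\to\infty$.
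\end{proof}

\subsection{The Proof of Theorem \ref{thm:ineq}}

Assume $\orb>-\infty$. Along a subsequence of $N$, choose sets $\Gamma_N=\Gamma(\xi^N;m_N,\delta_N)$ with $m_N\to\infty$, $\delta_N\to0$ and $N^{-2}\log\gamma(\Gamma_N)\to\orb$. Let $\mu^N$ be $\gamma$ conditioned on $\Gamma_N$. Then $N^{-2}\Ent(\mu^N)\to-\orb$.

Let $(Y_\alpha)$ be an orthonormal basis of $\mathfrak u(N)$, so that $\sum_\alpha Y_\alpha BY_\alpha=-\tr(B)1$. Let $\partial_{i,\alpha}$ be differentiation along $e^{sY_\alpha}U_i$. For polynomials $f_i$ evaluated at $(U_k\xi^N_kU_k^*)_k$, the functions $F_{i,\alpha}=\tr(Y_\alpha f_i)$ satisfy
\[ \sum_\alpha\partial_{i,\alpha}F_{i,\alpha}=\tr\otimes\tr(\delta_if_i),\qquad\sum_\alpha|F_{i,\alpha}|^2=N^{-2}\tr(f_i^*f_i). \]
For $t>0$, integration by parts and Cauchy--Schwarz give
\[ \Big|\int\sum_i\tr\otimes\tr(\delta_if_i)\,d\mu_t^N\Big|^2\le\frac{I(\mu_t^N)}{N^2}\int\sum_i\tr(f_i^*f_i)\,d\mu_t^N. \]
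Let $N\to\infty$. The Riesz representation theorem shows that $\varphi^*(\tau_t)\le\liminf_NN^{-2}I(\mu^N_t)$. Fatou's lemma and \eqref{eq:debruijn} complete the proof.\hfill$\square$

\subsection{An Upper Bound for the Entropy Cost}

\begin{lemma}\label{lem:upper}
If bounded tuples $(U_i\xi_i^NU_i^*)$ converge in probability to $\tau$ under $\mu^N$, then
\[ -\orb(\tau_t)\le\liminf_N\frac{W_2(\mu^N,\gamma)^2}{2tN^2}. \]
In particular, if $\tau$ admits microstates then $\orb(\tau_t)>-\infty$ for all $t>0$.
\end{lemma}

\begin{proof}
Each microstate set $\Gamma=\Gamma(\xi^N;m,\delta)$ for $\tau_t$ has $\mu_t^N(\Gamma)\to1$. Combine the entropy inequality $-\mu_t^N(\Gamma)\log\gamma(\Gamma)\le\Ent(\mu_t^N)+\log2$ with (R1). For the last assertion, take for $\mu^N$ a point mass, and note that $U(N)^n$ has diameter $O(N)$.
\end{proof}

\section{A Representation with Two Growth Rates}\label{sec:rep}

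Throughout Sections \ref{sec:rep} and \ref{sec:model}, $(A_1,\dots,A_n)$ is one of
\begin{equation}\label{eq:cases}
(\C^2,\C^2,\C^2),\qquad(\C^2,\C^3),\qquad(\C^2,M_2),
\end{equation}
with arbitrary faithful tracial states $\tau^{(i)}$. Writing $d_i=\dim A_i$, we have in each case
\begin{equation}\label{eq:euler}
\sum_i(1-1/d_i)\ge7/6.
\end{equation}

Choose an orthonormal basis $\cE_i$ of $\ker\tau^{(i)}$ consisting of invertible self-adjoint elements. For $M_2$ take the Pauli matrices. Elements of $\cE_i$ are \emph{letters of color $i$}. A \emph{word} is a product of letters in which neighbors have different colors. The words, including the empty one, form a basis of $\cA$. A nonempty word has \emph{type} $(i,j)$ if its first and last colors are $i$ and $j$. Let $\cW_\ell$ be the set of words of type $(1,2)$ and length $\ell$, and let $\cP$ be the span of all words of type $(1,2)$. Thus $\cP$ is an algebra in which words multiply by concatenation.

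Let $\G=\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$, with generators $s_1,s_2,s_3$. Put $d=18$ and $\cC=M_d\otimes C_r^*(\G)$. This $C^*$-algebra is simple \cite{PS}.

\begin{proposition}\label{prop:rep}
There are a unital $*$-homomorphism $\pi:\cA\to\cC$ and $\theta_*\in(0,1)$ such that:
\begin{itemize}
\item[(a)] $\pi(\cP)$ is norm dense in $\cC$;
\item[(b)] $\lim_\ell\|(\pi(w))_{|w|=\ell}\|_\oh^{1/\ell}=1/\theta_*$;
\item[(c)] for some $\ell$ there are $b_w\in\cC$, $w\in\cW_\ell$, with $\theta_*^\ell\sum_w\pi(w)b_w=1$ and
\begin{equation}\label{eq:rowcol}
\Big\|\sum_wb_w^*b_w\Big\|<\frac14,\qquad\Big\|\sum_wb_wb_w^*\Big\|<\frac14.
\end{equation}
\end{itemize}
\end{proposition}

Property (c) reflects the fact that $\sum\pi(w)\pi(w)^*$ grows exponentially faster than $\sum\pi(w)\otimes\overline{\pi(w)}$. The gap will come from Kesten's inequality $2\sqrt2<3$.

\subsection{Transfer Operators}

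On any $\cA$-bimodule define $\eta_i(y)=\sum_{e\in\cE_i}eye$. On $n$-tuples define the non-backtracking operator $(\cT y)_i=\sum_{j\ne i}\eta_j(y_j)$. Then
\begin{equation}\label{eq:powers}
(\cT^\ell y)_i=\sum w\,y_{j(w)}\,w^*,
\end{equation}
where the sum is over words of length $\ell$ not starting with color $i$, and $j(w)$ is the last color of $w$.

We can write $1+\eta_i=\sum_jm_j\Pi_j$ with $m_j>0$ and mutually orthogonal idempotents $\Pi_j$. If $A_i$ is abelian with minimal projections $p_j$, then $\Pi_jy=p_jyp_j$ and $m_j=1/\tau^{(i)}(p_j)$. If $A_i=M_2$ there is one term, with $m=4$ and $\Pi$ the average over conjugation by $1$ and the Pauli matrices. Thus for $0<z<1$,
\[ (1+z\eta_i)^{-1}=\frac1{1-z}-\sum_j\Big(\frac1{1-z}-\frac1{1-z+zm_j}\Big)\Pi_j. \]
As in the Ihara--Bass formula, introduce $H(z)=\sum_i(1+z\eta_i)^{-1}-(n-1)$. It has the form
\begin{equation}\label{eq:H}
H(z)y=\lambda(z)y-\sum_aaya,
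\end{equation}
where $\lambda(z)$ is a scalar, and $a$ runs over a finite set of self-adjoint elements, depending on $z$, which contains a basis of each $A_i$. Direct substitution gives
\begin{equation}\label{eq:IB}
y_i=(1+z\eta_i)^{-1}y\ \text{ for all }i\quad\Longrightarrow\quad y_i-z\sum_{j\ne i}\eta_j(y_j)=H(z)y.
\end{equation}

Moreover, \emph{if $H(z)$ is invertible then so is $1-z\cT$}. Indeed, with $s=z\sum_j\eta_jy_j$, the system $(1-z\cT)(y_i)=(g_i)$ is equivalent to
\[ y_i=(1+z\eta_i)^{-1}(g_i+s),\qquad H(z)s=\sum_iz\eta_i(1+z\eta_i)^{-1}g_i. \]

\subsection{A Finite-Dimensional Starting Point}

Write $A_i=\bigoplus_jM_{n_j}$. Call a representation of $\cA$ on $\C^d$ \emph{balanced} if, for each $i$, the $j$th summand of $A_i$ has multiplicity $dn_j/d_i$.

\begin{lemma}\label{lem:irred}
There is an irreducible balanced representation $\pi_0$.
\end{lemma}

\begin{proof}
Balanced representations form a manifold of dimension $d^2\sum_i(1-1/d_i)$. Consider those which split into pieces of dimensions $d',d''>0$, with multiplicities $\mu'_{ij},\mu''_{ij}$. Parametrize them by the subspace and the two restrictions. Their codimension is then at least
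\[ \sum_i\Big(2d'd''-2\sum_j\mu'_{ij}\mu''_{ij}\Big)-2d'd''. \]
By Cauchy--Schwarz, $\sum_j\mu'_{ij}\mu''_{ij}=dd'/d_i-\sum_j(\mu'_{ij})^2\le d'd''/d_i$. The codimension is therefore positive, by \eqref{eq:euler}. There are finitely many choices of multiplicities.
\end{proof}

\begin{lemma}\label{lem:dense}
If $\pi=\pi_0$, or if $\pi:\cA\to\cC$ is sufficiently close to $\pi_0\otimes1$ on the letters, then $\pi(\cP)$ and $\pi(\cA)$ have the same norm closure.
\end{lemma}

\begin{proof}
Let $\mathcal D=\overline{\pi(\cP)}$, and suppress $\pi$. A word $w\in\cP$ of length at most $4$ has spectrum in a union of small disjoint discs avoiding $0$. By Runge's theorem, $1,w^{-1}\in\mathcal D$.

In the first case of \eqref{eq:cases}, the group generated by $e_1e_2$, $e_1e_2e_3e_2$ and $e_1e_3e_2$ contains $e_3e_2$, then $e_1$, and then $e_2,e_3$.

In the other cases, let $\cE_1=\{e\}$. For distinct $f,f'\in\cE_2$ we have $f^{-1}f'=(ef)^{-1}ef'\in\mathcal D$. These elements generate $A_2$. This is clear for Pauli matrices. For $\C^3$, the values of $f^{-1}f'$ are distinct, since no nonzero element of trace zero is supported at one point. Hence $A_2\subset\mathcal D$, and $e=(ef)f^{-1}\in\mathcal D$.
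\end{proof}

\begin{lemma}\label{lem:perron}
Regard $M_d$ as a bimodule through $\pi_0$, and let $1/z_0$ be the spectral radius of $\cT$. Then $0<z_0<1$, and $H(z_0)$ is positive semidefinite with kernel $\C x$, where $x$ is positive definite and $\tr x^2=1$. Each $x_i=(1+z_0\eta_i)^{-1}x$ is positive definite, and $\kappa:=-\langle H'(z_0)x,x\rangle>0$.
\end{lemma}

\begin{proof}
We have $H(0)=1$. Since $\pi_0$ is balanced, $\langle H(z)1,1\rangle\to\sum_i1/d_i-(n-1)<0$ as $z\uparrow1$. So $H(z)$ is singular for some $z\in(0,1)$, and \eqref{eq:IB} gives $z_0<1$.

The positive map $\cT$ has an eigenvector $(x_i)\ne0$ with $x_i\ge0$ and eigenvalue $1/z_0$. As letters are invertible, all the $x_i$ have the same rank. By \eqref{eq:powers}, the range of $x_2$ is invariant under $\pi_0(\cP)=M_d$. Thus every $x_i$ is invertible.

The matrix $x=(1+z_0\eta_i)x_i=z_0\sum_j\eta_jx_j$ is independent of $i$ and positive definite, and $H(z_0)x=0$. The completely positive map in \eqref{eq:H} is self-adjoint and irreducible. By the Perron--Frobenius theorem \cite{EH}, $x$ spans its top eigenspace. Finally, after normalization, $\kappa=\sum_i\tr(x_i\eta_i(x_i))>0$.
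\end{proof}

\subsection{A Non-Amenable Perturbation}

For a tuple $h=(h_1,\dots,h_n)$ of self-adjoint $d\times d$ matrices, let $\dot\pi_h:\cA\to M_d$ be the derivation given by $\sqrt{-1}\,[h_i,\pi_0(a)]$ on $A_i$. These derivations form a real vector space of dimension $d^2\sum_i(1-1/d_i)$, in which the inner ones have dimension $d^2-1$. So there is a real space $V$ of tuples, with $\dim V\ge d^2/6=54$, such that $\dot\pi_h$ is not inner for $0\ne h\in V$.

For $h^1,h^2,h^3\in V$ define
\begin{equation}\label{eq:pi}
\pi_\e(a)=v_i(\pi_0(a)\otimes1)v_i^*\quad(a\in A_i),\qquad v_i=\exp\Big(\sqrt{-1}\,\e\sum_\nu h_i^\nu\otimes s_\nu\Big).
\end{equation}
Let $L_\nu,R_\nu$ denote left and right multiplication by $s_\nu$, viewed in $\ell^1(\G\times\G)$. For $\pi_\e$, the operator $H(z)$ is an analytic function of $(z,\e)$ with values in $\mathrm{End}(M_d)\otimes\ell^1(\G\times\G)$. Write it in blocks for $M_d=\C x\oplus x^\perp$. Near $(z_0,0)$ the block $H_{11}$ is invertible, and we may form the Schur complement
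\[ S(z,\e)=H_{00}-H_{01}H_{11}^{-1}H_{10}\in\ell^1(\G\times\G). \]

\begin{lemma}\label{lem:schur}
There are linearly independent $h^1,h^2,h^3\in V$ and a real number $c$ such that
\[ S(z,\e)=-\kappa(z-z_0)+\e^2\Big(c-\sum_{\nu=1}^3L_\nu R_\nu\Big)+O\big(\e^3+\e|z-z_0|+|z-z_0|^2\big). \]
\end{lemma}

\begin{proof}
Expanding the exponentials gives
\begin{align*}
S(z_0,\e)={}&\e\sum_\nu\big(\alpha_1(h^\nu)L_\nu+\alpha_2(h^\nu)R_\nu\big)\\
&+\e^2\sum_{\mu,\nu}\big(\beta_1(h^\mu,h^\nu)L_\mu L_\nu+\beta_2(h^\mu,h^\nu)R_\mu R_\nu-\beta(h^\mu,h^\nu)L_\mu R_\nu\big)+O(\e^3).
\end{align*}
The coefficients are complex-valued real-linear and real-bilinear forms depending only on $\pi_0$. We claim that $\beta(h,h)>0$ if $0\ne h\in V$ and $\alpha_1(h)=\alpha_2(h)=0$.

Let $\pi_\pm$ be obtained from $\pi_0$ by conjugating $A_i$ by $\exp(\pm\sqrt{-1}\,\e h_i)$. Let $\mu_{+-}$ be the least eigenvalue of $H(z_0)$ on $M_d$, with $\pi_+$ acting on the left and $\pi_-$ on the right. Define $\mu_{++},\mu_{--}$ similarly. The same expansion, with a single direction $h$ and scalars $L,R=\pm1$, shows that up to $O(\e^3)$,
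\[ \mu_{++}=\mu_{--}=\e^2(\beta_1+\beta_2-\beta)(h,h),\qquad\mu_{+-}=\e^2(\beta_1+\beta_2+\beta)(h,h). \]
In particular $\beta(h,h)$ and $(\beta_1+\beta_2)(h,h)$ are real.

Let $y=u|y|=x+O(\e)$ be a unit eigenvector for $\mu_{+-}$. Applying \eqref{eq:H} and completing the square gives
\[ \mu_{+-}\ge\frac{\mu_{++}+\mu_{--}}2+\frac12\sum_a\big\||y|^{1/2}\big(u^*\pi_+(a)u-\pi_-(a)\big)|y|^{1/2}\big\|_2^2. \]
Here $u=1+O(\e)$, so the expression in parentheses is $2\e\dot\pi_h(a)+[\pi_0(a),u-1]+O(\e^2)$. Since $\dot\pi_h$ is not inner and $x$ is invertible, the sum is at least a positive multiple of $\e^2$. This proves the claim.

Now choose nonzero $h^1,h^2,h^3$ successively, so that $\alpha_1,\alpha_2$ vanish on each, and $\beta,\beta_1,\beta_2$ vanish on $(h^\mu,h^\nu)$ for $\mu\ne\nu$. Each choice is subject to at most $4+24<54$ real linear conditions. Rescale so that $\beta(h^\mu,h^\nu)=\delta_{\mu\nu}$; this also shows linear independence. The formula follows from $L_\nu^2=R_\nu^2=1$ and $\partial_zS(z_0,0)=-\kappa$.
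\end{proof}

\subsection{The Proof of Proposition \ref{prop:rep}}

We take $\pi=\pi_\e$, with the directions of Lemma \ref{lem:schur} and $\e>0$ small.

\medskip\noindent\emph{Part (a).} By Lemma \ref{lem:dense}, it suffices to show that $\mathcal D=\overline{\pi(\cA)}$ equals $\cC$. Each $\pi(f)$ is the value at $t_\nu=\e s_\nu$ of a noncommutative power series with coefficients in $M_d$ and constant term $\pi_0(f)$. All series below are independent of $\e$ and absolutely convergent near $0$.

Lift the standard matrix units $E_{ab}$ of $M_d$ to $\cA$. Their images under $\pi$ are approximate matrix units. The usual correction, by Riesz projections and polar decompositions, produces exact matrix units $F_{ab}\in\mathcal D$. It uses only holomorphic functional calculus, so $F_{ab}$ is given by such a series, with constant term $E_{ab}$. Then $u=\sum_aF_{a1}E_{1a}=1+\sum_\nu u_\nu t_\nu+\cdots$ satisfies $u^{-1}F_{ab}u=E_{ab}$. Hence $u^{-1}\mathcal Du=M_d\otimes\mathcal D_0$ for a closed unital algebra $\mathcal D_0\subset C_r^*(\G)$. This algebra contains the entries of
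\[ u^{-1}\pi(f)u=\pi_0(f)+\sum_\nu\big(\dot\pi_{h^\nu}(f)+[\pi_0(f),u_\nu]\big)t_\nu+\cdots. \]

The derivations $\dot\pi_{h^\nu}$ preserve adjoints and are real-linearly independent modulo inner derivations. They are therefore complex-linearly independent modulo inner derivations. Taking linear combinations of entries, we find series $t_\nu+g_\nu(t)$, with $g_\nu$ of order at least two, whose values $y_\nu$ at $t=\e s$ lie in $\mathcal D_0$. For small $\e$, the iteration $t\mapsto y-g(t)$ is a contraction on a small ball. Started at $0$, it stays in $\mathcal D_0^3$ and converges to $\e s$. Thus $\mathcal D_0=C_r^*(\G)$ and $\mathcal D=\cC$.

\medskip\noindent\emph{Part (b).} Consider the bimodule of Hilbert--Schmidt operators on $\C^d\otimes\ell^2(\G)$, and let $1/z_*$ be the spectral radius of $\cT$ there. By \eqref{eq:powers}, $\|\cT^\ell\|$ is comparable to $\|(\pi(w))_{|w|=\ell}\|_\oh^2$. So (b) holds with $\theta_*=\sqrt{z_*}$. At $\e=0$ the spectrum of $\cT$ is finite, so $z_*\to z_0$ as $\e\to0$. In particular $\theta_*<1$.

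\medskip\noindent\emph{Part (c).} On the same bimodule, $\cT$ preserves the normal generating cone of positive tuples. Its spectral radius therefore belongs to its spectrum. It follows that $H(z_*)$ is not invertible, and hence $S(z_*,\e)$ is not invertible on the Hilbert--Schmidt operators of $\ell^2(\G)$. There $\|\sum_\nu L_\nu R_\nu\|=2\sqrt2$, by Fell absorption and Kesten's formula. Lemma \ref{lem:schur} gives first $z_*-z_0=O(\e^2)$, and then
\[ z_*\ge z_0+(c-2.9)\e^2/\kappa. \]
Put $z_\pm=z_0+(c-3\pm0.01)\e^2/\kappa$. For small $\e$,
\begin{equation}\label{eq:gap}
z_+<z_+^2/z_-=z_0+(c-2.97)\e^2/\kappa+O(\e^4)<z_*.
\end{equation}

Now use the bimodule $\cC$, where $\sum_\nu L_\nu R_\nu1=3$. For $z=z_\pm$, the self-adjoint element $y=(1-H_{11}^{-1}H_{10})(x\otimes1)$ satisfies
\[ H(z_\pm)y=x\otimes S(z_\pm,\e)1=x\otimes(\mp0.01\e^2+O(\e^3)). \]
The elements $y_i=(1+z\eta_i)^{-1}y=x_i\otimes1+O(\e)$ are positive and invertible. By \eqref{eq:IB}, we have $z\cT(y_i)\le(y_i)$ when $z=z_-$, and the reverse inequality when $z=z_+$. Iterating and using \eqref{eq:powers}, we get
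\[ \sum_{|w|=\ell}\pi(w)\pi(w)^*\le Cz_-^{-\ell}, \]
while the subsum over words not starting with color $1$ is at least $C^{-1}z_+^{-\ell}$.

Prefix a letter of color $1$ to the latter words. If $n=3$, also append two letters so as to end with color $2$. Since letters are invertible, for all large even $\ell$ we obtain
\[ \Sigma:=\sum_{w\in\cW_\ell}\pi(w)\pi(w)^*\ge C^{-1}z_+^{-\ell}, \]
after enlarging $C$. Set $b_w=\theta_*^{-\ell}\pi(w)^*\Sigma^{-1}$, so that $\theta_*^\ell\sum\pi(w)b_w=1$. The set of all words of length $\ell$ is closed under adjoints, so
\[ \Big\|\sum b_w^*b_w\Big\|\le C\Big(\frac{z_+}{z_*}\Big)^\ell,\qquad\Big\|\sum b_wb_w^*\Big\|\le C^3\Big(\frac{z_+^2}{z_-z_*}\Big)^\ell. \]
Both tend to zero by \eqref{eq:gap}.\hfill$\square$

\subsection{Polynomials Above the Threshold}

Fix $\pi$ and $\theta_*$ from now on. Given $\theta\in(0,1)$, define the linear map $\phi:\cA\to\cC$ by $\phi(w)=\theta^{|w|}\pi(w)$. It is multiplicative on $\cP$. For $f=\sum c_w\otimes w$ with scalar or matrix coefficients, put
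\[ |f|=\sum_\ell\|(c_w)_{|w|=\ell}\|_\oh. \]
Then $|f^*|=|f|$, and $|fg|\le|f||g|$ whenever the words of $f$ and $g$ multiply by concatenation.

\begin{lemma}\label{lem:poly}
If $\theta>\theta_*$, there is $f\in\cP$ with $|f|<\frac14$ and $\|\phi(f)-1\|<\frac14$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the set of norm limits of $\phi(f_j)$ with $f_j\in\cP$ and $|f_j|\to0$. By Proposition \ref{prop:rep}(a), it is a closed two-sided ideal of $\cC$. Since $\cC$ is simple, we need only show that $\mathcal I\ne0$.

The numbers $\Omega_\ell=\|(\phi(w))_{w\in\cW_\ell}\|_\oh$ are unbounded. This follows from (b), because words of any given type become words of type $(1,2)$ on attaching at most two fixed invertible letters. Take $f=\sum_{w\in\cW_\ell}\overline{P\phi(w)P}\otimes w$, where $P$ is a finite-rank projection on $\C^d\otimes\ell^2(\G)$. Then $|f|\le\Omega_\ell$, while $\|\phi(f)\|\to\Omega_\ell^2$ as $P\uparrow1$. So $\|\phi(f)\|/|f|$ is unbounded on matrices over $\cP$.

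Multiplying $\cP$ by a letter shows that the words of type $(i,i)$ also have dense span under $\phi$, for $i=1,2$. Choose self-adjoint combinations $c_i$ of these with $\phi(c_i)\ge\frac12$. Then $g=fc_1f^*c_2$ is a matrix over $\cP$ with $|g|\le|c_1||c_2||f|^2$. Moreover $\phi(g)$ is similar to a positive element of norm at least $\frac14\|\phi(f)\|^2$. After choosing $f$ and rescaling, we may assume that this positive element has norm $1$ and that $|g|<r<1$.

Let $F$ be $0$ on the disc $|z|\le r$ and $z-r$ on $[r,1]$. By Mergelyan's theorem, $F$ is a uniform limit on this set of polynomials $F_j$ with $F_j(0)=0$. Cauchy's estimates give $|F_j(g)|\to0$, whereas $\phi(F_j(g))\to F(\phi(g))\ne0$. Some matrix entry of the limit is a nonzero element of $\mathcal I$.
\end{proof}

\section{The Liberation of a Small Summand}\label{sec:model}

\subsection{The Model}

Let $\omega$ be the trace on $\cC''=M_d\otimes L(\G)$. The parameter $\rho>0$ will run through a fixed sequence tending to zero. For small $\rho$, the functional $\sigma_i=(\tau^{(i)}-\rho\,\omega\circ\pi)/(1-\rho)$ is a faithful tracial state on $A_i$. Form
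\[ \cM_0=\Big(\mathop{*}_i\,(A_i,\sigma_i)\Big)\oplus\cC'', \]
with weights $1-\rho$ and $\rho$. The embeddings $a\mapsto a\oplus\pi(a)$ define a joint law $\tau^\rho$ with marginals $\tau^{(i)}$. We study its liberation $\tau^\rho_t$. Put
\[ \theta=e^{-t},\qquad t_*=-\log\theta_*>0. \]

\begin{lemma}\label{lem:rough}
The law $\tau^\rho$ admits microstates, and $\varphi^*(\tau_t^\rho)\le C\rho/t^2$ with $C$ independent of $\rho$ and $t$.
\end{lemma}

\begin{proof}
Let $k=\lfloor\rho N\rfloor$. Take $\xi_i=\xi_i'\oplus\xi_i''$, where $(\xi'_i)$ are joint $k\times k$ microstates for $(\pi(A_i))$, and $\xi''_i$ are microstates for $(A_i,\sigma_i)$. If $\mu^N$ is Haar measure on $(1_k\oplus U(N-k))^n$, the rotated tuples converge in probability to $\tau^\rho$.

Given a Haar unitary $U$, choose a unitary $W$, depending only on the first $k$ columns of $U$, which has those same columns and satisfies $\operatorname{rank}(W-1)\le2k$. Then $W^*U$ is Haar distributed in $1_k\oplus U(N-k)$. This coupling gives $W_2(\mu^N,\gamma)^2\le20nNk$. By Lemma \ref{lem:decay}, Theorem \ref{thm:ineq} and Lemma \ref{lem:upper},
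\[ \tfrac t4\varphi^*(\tau_t^\rho)\le i^*(\tau^\rho_{t/2})\le-\orb(\tau^\rho_{t/2})\le20n\rho/t.\qedhere \]
\end{proof}

Fix $t>0$, and let $\cM=\cM_0*W^*(u_1)*\dots*W^*(u_n)$ with $u_i=u_i(t)$. \emph{From now on we identify $a\in A_i$ with $u_i(a\oplus\pi(a))u_i^*$.} These elements generate a subalgebra $\cN\subset\cM$. Write $p=0\oplus1$, $q=1-p$ and $D=\C q\oplus\cC''$. We regard $\phi$ as taking values in $p\cM p$, so that $\phi(1)=p$.

The algebras $A_i\oplus\cC''$ are free over $D$ in $\cM_0$. By associativity of free products, the algebras
\[ B_i=(A_i\oplus\cC'')\vee W^*(u_i) \]
are free over $D$. Each $B_i$ contains the letters of color $i$.

\begin{lemma}\label{lem:corner}
There are projections $Q_1,\dots,Q_n$ on $L^2(\cM)$, orthogonal to each other and to $p$, such that
\[ \|(1-Q_i)e(1-Q_i)-\phi(e)\|=O(\sqrt\rho),\qquad e\in\cE_i. \]
In particular $\|pap-\phi(a)\|=O(\sqrt\rho)$ for $a\in A_i$.
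\end{lemma}

\begin{proof}
Write $e_0=e\oplus\pi(e)\in\cM_0$ and $u_i=\sqrt\theta+u^\circ$. In the free product of $\cM_0$ with $W^*(u_1,\dots,u_n)$, let $P$ project onto the reduced words starting in the second factor. Then $PpP=\rho P$. Also $P^\perp yP^\perp=0$ for $y=u^\circ$ and for $y=u^\circ e_0u^{\circ*}$, so $\|pyp\|\le2\sqrt\rho\|y\|$ for these $y$. As $e_0$ commutes with $p$, we obtain $pep=\phi(e)+O(\sqrt\rho)$. Moreover
\[ \E_De=\theta\,\E_De_0=\phi(e)+O(\rho)q. \]

Next let $P_i$ project onto the reduced words over $D$ which start in $B_i\ominus D$. It commutes with $D$, and $P_i^\perp bP_i^\perp=\E_D(b)P_i^\perp$ for $b\in B_i$. With $e^\circ=e-\E_De$, we have $\|pe^\circ p\|=O(\sqrt\rho)$, $P_i^\perp e^\circ P_i^\perp=0$, and
\[ \|pe^\circ P_i^\perp\|^2\le\|\E_D(e^\circ pe^\circ)\|\le\max\Big\{\|pe^\circ p\|^2,\ \frac{\rho\|e^\circ\|^2}{1-\rho}\Big\}=O(\rho). \]
Take $Q_i=qP_i$, so that $1-Q_i=p+qP_i^\perp$.
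\end{proof}

\subsection{Fisher Information After the Critical Time}

\begin{proposition}\label{prop:after}
For each fixed $t>t_*$, we have $\varphi^*(\tau_t^\rho)=O(\rho^2)$ as $\rho\to0$.
\end{proposition}

We will construct a basis of $\cA$ dual to an almost orthonormal family in $L^2(\cM)$. The use of such a triangular test family is inspired by the low-degree estimation bounds of Schramm and Wein \cite{SW}. To treat all degrees at once, we use generating functions.

Introduce symbols $Z_w$, commuting with all coefficients, such that $Z_vZ_w=Z_{vw}$ if the concatenation is a word, and $Z_vZ_w=0$ otherwise. Fix $1<\alpha<\theta_*/\theta$. For a $C^*$-algebra $B$, the formal series $y=\sum y_wZ_w$ with coefficients in $B$ and
\[ \|y\|=\sum_\ell\alpha^\ell\|(y_w)_{|w|=\ell}\|_\oh<\infty \]
form a Banach algebra $\cZ(B)$. Let $\cZ_0(B)$ consist of those without constant term. Linear maps act coefficientwise, with norm at most their completely bounded norm. Put $\mathbf e_i=\sum_{e\in\cE_i}eZ_e$ and $\tau_q(y)=\tau(qyq)/(1-\rho)$.

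Given $a_i\in\cZ_0(A_i)$ and $r_i\in\cZ_0(\cC'')$, define formal series
\[ x_i=1-(1+a_i)^{-1},\quad\check r_i=\sum_{j\ne i}r_j,\quad g=\Big(1-\sum_jr_j\Big)^{-1},\quad G_i=(1-x_i-\check r_i)^{-1}. \]
Note that $g$ has coefficients in $D$, and $qg=gq=q$.

\begin{lemma}\label{lem:solve}
For small $\rho$ one can choose $a_i,r_i$, with $\|r_i\|$ and $\|g\|$ bounded independently of $\rho$, such that
\begin{equation}\label{eq:solved}
\E_DG_i=g,\qquad\tau_q\big(eq(G_i-1)\big)=Z_e\quad(e\in\cE_i).
\end{equation}
\end{lemma}

\begin{proof}
The conditions are equivalent to
\begin{equation}\label{eq:system}
\sum_{a\in\{1\}\cup\cE_i}\tau_q\big(aq(G_i-1)\big)a-\mathbf e_i=0,\qquad\E_D(pG_ip)^{-1}+\check r_i+r_i-p=0,
\end{equation}
where elements of the corner of $p$ are inverted in that corner. The unknowns range over a Banach space independent of $\rho$. We work near the point $a_i=\mathbf e_i$, $r_i=\phi(\mathbf e_i)$. At this point $r_i^2=0$, and $pg=\sum_w\phi(w)Z_w$ belongs to $\cZ(\cC'')$, by Proposition \ref{prop:rep}(b) and the choice of $\alpha$. Hence $p+\phi(a_i)$ and
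\[ p-(p+\phi(a_i))\check r_i=(p+r_i)(p-r_i-\check r_i) \]
are invertible there.

Put $m_i=p(1+a_i)p$. By Lemma \ref{lem:corner} and the finite dimension of $A_i$, we have $m_i=p+\phi(a_i)+O(\sqrt\rho)$. So on a fixed ball about our point, $m_i$ and $p-m_i\check r_i$ have uniformly bounded inverses for small $\rho$. The resolvent identity gives
\[ G_i=(1+a_i)+(1+a_i)\check r_i(p-m_i\check r_i)^{-1}(1+a_i),\qquad pG_ip=(m_i^{-1}-\check r_i)^{-1}. \]
For $a,b,b'\in A_i$, the functional $y\mapsto\tau_q(aqbyb')$ has norm $O(\rho)$ on $p\cM p$, and $\tau_q(aqb)=\tau(ab)+O(\rho)$. Expanding $a_i$ in a basis of $A_i$, we see that \eqref{eq:system} has the form
\[ a_i-\mathbf e_i+O(\rho)=0,\qquad r_i+(p+\phi(a_i))^{-1}-p+O(\sqrt\rho)=0. \]

The errors are holomorphic, have no constant term in $Z$, and are bounded as indicated uniformly on the ball. By Cauchy's estimate, their derivatives are $O(\sqrt\rho)$ on a smaller ball. Without the errors, the left sides vanish at the center, and their derivative is triangular with identity diagonal. The contraction principle gives solutions converging to the center as $\rho\to0$.
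\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:after}]
Take $a_i,r_i$ from Lemma \ref{lem:solve}. Set $y_i=x_i-r_i$ and $\zeta_i=y_i(1-gy_i)^{-1}$. Then $G_i=g+g\zeta_ig$, so $\zeta_i$ has coefficients in $B_i\ominus D$. Consider the formal series
\[ G=\Big(1-\sum_ix_i\Big)^{-1}=\sum_vG_vZ_v,\qquad G_v\in\cA. \]
Expanding $G=(g^{-1}-\sum y_i)^{-1}$ in $\cM$ and grouping consecutive equal colors gives
\begin{equation}\label{eq:G}
G=g+\sum_{m\ge1}\ \sum_{i_1\ne i_2\ne\dots\ne i_m}g\zeta_{i_1}g\zeta_{i_2}\cdots g\zeta_{i_m}g.
\end{equation}

For a letter $e\in\cE_i$, put $\tilde e=qeq-\tau_q(e)q\in B_i\ominus D$. For a word $w$, let $\tilde w$ be the corresponding product, the empty product being $q$. By \eqref{eq:solved}, $\E_D(\tilde e\zeta_i)=Z_eq$. Freeness over $D$, the relation $qg=q$ and \eqref{eq:G} now give $\tau_q(\tilde w^*G)=Z_w$. In other words,
\[ \tau_q(\tilde w^*G_v)=\delta_{vw}. \]
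Thus the $G_v$ are linearly independent. Since $G_v$ is a combination of words of length at most $|v|$, they form a basis of $\cA$, and every $f\in\cA$ is the finite sum
\begin{equation}\label{eq:expand}
f=\sum_v\tau_q(\tilde v^*f)G_v.
\end{equation}

The series $y_iG$ is the sum of the products $\zeta_{i_1}g\cdots\zeta_{i_m}g$ with $i_1=i$. So $\E_D(y_iG)=0$, and similarly $\E_D(Gy_i)=0$. Since $\delta_iG=Gx_i\otimes G-G\otimes x_iG$, we obtain
\[ \lambda:=\tau\otimes\tau(\delta_iG)=\tau(gr_i)\tau(g)-\tau(g)\tau(r_ig). \]
On $\cC''$ we have $\tau=\rho\omega$. Therefore $\|\lambda\|\le2\rho\|g\|^2\|r_i\|=O(\rho)$ in $\cZ(\C)$.

In $L^2(q\cM q,\tau_q)$, the vectors $\tilde v$ with different color sequences are orthogonal. For a fixed color sequence, their Gram matrix is a tensor product of matrices $(\tau_q(\tilde e\tilde e'))_{e,e'}=1+O(\rho)$. For small $\rho$ it has norm at most $\alpha^{2|v|}$. Hence $\sum_v\overline{\lambda_v}\,\tilde v$ converges in $L^2$, with norm at most $\|\lambda\|$. By \eqref{eq:expand},
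\[ |\tau\otimes\tau(\delta_if)|=\Big|\sum_v\lambda_v\tau_q(\tilde v^*f)\Big|\le O(\rho)\|f\|_2. \]
So $j_i$ exists and $\|j_i\|_2=O(\rho)$.
\end{proof}

\subsection{Entropy Before the Critical Time}

\begin{proposition}\label{prop:before}
There is $c>0$, independent of $t$, such that for each $0<t<t_*$ we have $-\orb(\tau_t^\rho)\ge c\rho$ for all sufficiently small $\rho$.
\end{proposition}

Fix the length $\ell$ of Proposition \ref{prop:rep}(c). Put
\[ K_0=\sum_{e_1\cdots e_\ell\in\cW_\ell}\ \prod_j(\|e_j\|+1),\qquad K=K_0+2. \]
We show that $\cN$ contains an approximate solution of the equation $\Psi=\sum_{w\in\cW_\ell}w\Psi b_w$, and that randomly rotated matrices very rarely admit one. Both steps use the following computation.

\begin{lemma}\label{lem:pingpong}
Let the letters be represented by self-adjoint elements of a unital $C^*$-algebra. Let $p,Q_1,\dots,Q_n$ be mutually orthogonal projections, and put $Q_i'=1-p-Q_i$. Suppose that
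\[ (1-Q_i)e(1-Q_i)=pep,\qquad Q_i'ee'Q_i'=\delta_{ee'}Q_i'\qquad(e,e'\in\cE_i). \]
\begin{itemize}
\item[(1)] If $w=e_1\cdots e_m$ has type $(i,j)$, then $(1-Q_i)w(1-Q_j)=(pe_1p)\cdots(pe_mp)$.
\item[(2)] If $w,w'$ have the same length and last color $j$, then $Q_j'w^*w'Q_j'=\delta_{ww'}Q_j'$.
\item[(3)] Each $f\in\cP$ is upper triangular for $1=Q_1+p+Q_1'$, and its first and last diagonal blocks have norm at most $|f|$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), write $w=e_1v$, where $v$ starts with color $i'\ne i$. By induction,
\[ v(1-Q_j)=(pe_2p)\cdots(pe_mp)+Q_{i'}v(1-Q_j). \]
Both terms have range under $1-Q_i$, where $(1-Q_i)e_1$ acts as $pe_1p$.

For (2), the hypotheses say that the elements $eQ_i'$, $e\in\cE_i$, are partial isometries with initial projection $Q_i'$ and orthogonal ranges under $Q_i$. Since $Q_i\le Q_j'$ for $j\ne i$, the assertion follows by induction.

Triangularity follows from (1). By (2), $\|fQ_2'\|\le|f|$ and $\|f^*Q_1'\|\le|f|$. This gives (3), as $Q_1\le Q_2'$.
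\end{proof}

\begin{lemma}\label{lem:recover}
Let $0<t<t_*$ and $\delta>0$. For all small $\rho$, there are a projection $p'\in\cN$ of trace $\rho$, an element $\Psi\in\cN p'$, and elements $b_w\in p'\cN p'$ $(w\in\cW_\ell)$ satisfying \eqref{eq:rowcol}, such that
\[ \|\Psi\|\le K,\qquad\Psi^*\Psi\ge\tfrac12p',\qquad\Big\|\Psi-\sum_ww\Psi b_w\Big\|\le\delta. \]
\end{lemma}

\begin{proof}
Consider bounded sequences, indexed by $\rho$, in $\cN\subset\cM\subset B(L^2(\cM))$. Dividing by the sequences tending to zero in norm gives $C^*$-algebras $\mathfrak N\subset\mathfrak M\subset\mathfrak B$. Constant sequences embed $\cC$ in $p\mathfrak Mp$.

By Lemma \ref{lem:corner}, the first hypothesis of Lemma \ref{lem:pingpong} holds in $\mathfrak B$, with $pep=\phi(e)$. The second follows because $ee'-\delta_{ee'}$ is a combination of letters of the same color. In particular $pwp=\phi(w)$ for all words, so $p\,\overline{\cA}\,p\subset\cC$, where $\overline\cA$ is the closure of $\cA$ in $\mathfrak N$.

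\emph{Recovering $\cC$.} Take $f$ from Lemma \ref{lem:poly}. By Lemma \ref{lem:pingpong}(3), its spectrum lies in the discs of radius $\frac14$ about $0$ and $1$. The Riesz idempotent $J\in\overline\cA$ for the second disc is upper triangular with diagonal $(0,p,0)$. Multiplying out $J^2=J$ shows that $J=JpJ$. Hence
\begin{equation}\label{eq:JgJ}
Jp\,\phi(g)\,pJ=JgJ\in\mathfrak N,\qquad g\in\cP.
\end{equation}
The elements $pJJ^*p$ and $pJ^*Jp$ belong to $\cC$ and dominate $p$. Set $\Psi_0=Jp$ and $v=(pJJ^*p)^{-1/2}pJ$, so that $vv^*=p$. Since $\phi(\cP)$ is dense in $\cC$, \eqref{eq:JgJ} gives $\Psi_0\cC v\subset\mathfrak N$. Consequently
\[ v^*yv=(\Psi_0v)^*\,\Psi_0(\Psi_0^*\Psi_0)^{-1}yv\in\mathfrak N,\qquad y\in\cC. \]

\emph{Obtaining a uniform bound.} We have no control of $\|\Psi_0\|$ as $t\uparrow t_*$, so we improve $\Psi_0$ by iteration. Multiply the $b_w$ of Proposition \ref{prop:rep}(c) by $(\theta_*/\theta)^\ell<1$. Then \eqref{eq:rowcol} persists, and $\sum\phi(w)b_w=p$. The closed set
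\[ \mathcal S=\{\Psi\in\mathfrak Mp:\ \Psi\cC v\subset\mathfrak N,\ (1-Q_1)\Psi=p\} \]
contains $\Psi_0$. By Lemma \ref{lem:pingpong}(1), it is preserved by $T\Psi=\sum_ww\Psi b_w$. If $\zeta=Q_1\zeta$, part (2) gives
\[ \|T\zeta\|^2=\Big\|\sum_wb_w^*\zeta^*\zeta b_w\Big\|\le\tfrac14\|\zeta\|^2. \]
So $T$ has a fixed point $\Psi\in\mathcal S$. It satisfies $\Psi^*\Psi\ge p$ and
\[ \|\Psi-p\|\le2\|Tp-p\|=2\|Q_1Tp\|\le K_0. \]

Now $p'=v^*v$, $\Psi v$ and $v^*b_wv$ lie in $\mathfrak N$ and solve the required equation exactly, with room to spare in all the inequalities. Lift them to sequences in $\cN$, lifting $p'$ to projections. Since $p'$ and $p$ are equivalent in $\mathfrak M$, their lifts are equivalent in $\cM$ for small $\rho$, and so have the same trace.
\end{proof}

Fix microstates $\xi_i^N=(\xi^N(e))_{e\in\cE_i}$ for each $A_i$, with $\|\xi^N(e)\|\le\|e\|$. For $U\in U(N)^n$, let $w(U)$ be the word $w$ evaluated at $(U_i\xi_i^NU_i^*)$. Let $k=\lfloor\rho N\rfloor$. For $b=(b_w)_{w\in\cW_\ell}$ in $M_k$, define
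\[ F_b(U)=\min\Big\{k^{-1/2}\Big\|\Psi-\sum_ww(U)\Psi b_w\Big\|_{HS}:\ \Psi\in M_{N\times k},\ \|\Psi\|\le K,\ \|\Psi\|_{HS}^2\ge\tfrac k4\Big\}. \]

\begin{lemma}\label{lem:null}
There are $c_0,c>0$, depending only on the letters and $\ell$, such that for all small $\rho$,
\[ \limsup_NN^{-2}\log\gamma\{U:\ F_b(U)\le c_0\text{ for some $b$ satisfying \eqref{eq:rowcol}}\}\le-c\rho. \]
\end{lemma}

\begin{proof}
Embed each $A_i$, preserving the trace, in its own copy of $L(\mathbb F_2)$. By Kaplansky's theorem and Gram--Schmidt, its letters can be approximated arbitrarily well in $L^2$ by centered orthonormal self-adjoint elements $\hat e\in\C[\mathbb F_2]$ with $\|\hat e\|_{C^*(\mathbb F_2)}\le\|e\|+1$. In the regular representation of the free product of these $n$ groups, Lemma \ref{lem:pingpong} applies to the $\hat e$. Here $p=0$, and $Q_i$ projects onto the reduced words starting in the $i$th factor.

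Fix $b$ satisfying \eqref{eq:rowcol}. By parts (1) and (2) of that lemma, $X=\sum_w\hat w\otimes b_w^{\mathsf T}$ is a triangular $2\times2$ block operator whose diagonal blocks have norm at most $\frac12$. Also $\|X\|\le K_0$. Thus $\|X^m\|\le2^{-m}+m2^{1-m}K_0\le\frac14$ for some $m$ depending only on $K_0$.

Substitute independent Haar unitary matrices for the group generators, and call the result $X_N$. By (R3), with probability tending to $1$ uniformly in $b$, we have $\|X_N^m\|\le\frac12$. In that event
\[ \|(1-X_N)^{-1}\|\le2\sum_{j<m}K_0^j=:\frac1{8c_0}. \]
The operator $X_N$ acts on $M_{N\times k}$ by $\Psi\mapsto\sum\hat w\Psi b_w$. So the analogue of $F_b$ for the random matrices $\hat e$ is at least $4c_0$.

Sufficiently accurate bounded microstates of a finite-dimensional algebra are unitarily conjugate up to an arbitrarily small error in $\|\cdot\|_2$; see \cite{HMU}. Given $\delta>0$, we may therefore choose the $\hat e$ so that, with probability tending to $1$, the random matrices $\hat e$ are within $\delta$ of $U_i\xi^N(e)U_i^*$ in $\|\cdot\|_2$ for suitable $U_i$. Conjugating both families by a further independent Haar unitary for each $i$ makes $U$ Haar distributed. Replacing $\hat w$ by $w(U)$ changes the minimum by $O(\delta\sqrt{N/k})$. Taking $\delta$ small relative to $\sqrt\rho$, we conclude that the median of $F_b$ is at least $3c_0$ for large $N$, uniformly in $b$.

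The function $F_b$ is $Ck^{-1/2}$-Lipschitz in $U$ for $\|\cdot\|_{HS}$, and $C$-Lipschitz in $b$ for the operator norm, with $C$ independent of $\rho$. By (R2), $\gamma(F_b\le2c_0)\le2e^{-c_1Nk}$. The admissible $b$ have a $(c_0/C)$-net of size at most $e^{C_1k^2}$. So the event in the statement has probability at most $2e^{C_1k^2-c_1Nk}$. Take $c=c_1/2$ and $\rho\le c_1/(2C_1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:before}]
Take $\rho$ so small that Lemma \ref{lem:null} applies and Lemma \ref{lem:recover} holds with $\delta=c_0/2$. It suffices to show that, for large $N$, all sufficiently accurate orbital microstates for $\tau_t^\rho$ belong to the event of Lemma \ref{lem:null}.

If not, there is a sequence of tuples $U$ outside that event, with $N\to\infty$, for which $(U_i\xi_i^NU_i^*)$ converges to $\tau_t^\rho$. It defines a trace-preserving embedding of $\cN$ in a tracial ultraproduct of the $M_N$. Lift $p'$ to projections of rank $k$, and $\Psi$ to matrices of norm at most $K$ supported on these projections. Lift the $b_w$ to the corresponding $k\times k$ corners. Cutting on both sides by spectral projections of $\sum b_wb_w^*$ and $\sum b_w^*b_w$, we preserve \eqref{eq:rowcol} without changing the limits.

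Along the ultrafilter, $k^{-1}\|\Psi\|_{HS}^2$ has limit at least $\frac12$, and $k^{-1/2}\|\Psi-\sum w(U)\Psi b_w\|_{HS}$ has limit at most $c_0/2$. Thus $F_b(U)\le c_0$ for some members of the sequence, a contradiction.
\end{proof}

\section{The Failure of the Unification Conjecture}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that the algebras are as in \eqref{eq:cases}. Fix $0<s<t_*/2$ and put $t=t_*-s$. By Lemmas \ref{lem:decay} and \ref{lem:rough} and Proposition \ref{prop:after},
\[ i^*(\tau_t^\rho)=\frac12\int_{t_*-s}^{t_*+s}\varphi^*(\tau_r^\rho)\,dr+i^*(\tau^\rho_{t_*+s})\le Cs\rho+O_s(\rho^2), \]
with $C$ independent of $s$. Proposition \ref{prop:before} gives $-\orb(\tau_t^\rho)\ge c\rho$ for small $\rho$, with $c$ independent of $s$. This quantity is finite by Lemma \ref{lem:upper}. Choose $s<\e c/(2C)$, and then $\rho$ small.

Now consider general $A_1,\dots,A_n$. Each contains $\C^2$, and a von Neumann algebra of dimension at least $3$ either contains $\C^3$ or equals $M_2$. So, after reordering, there are subalgebras $A_i^0\subset A_i$ forming one of the tuples in \eqref{eq:cases}, followed by copies of $\C$.

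Start with the law $\tau^\rho$ of the $A_i^0$. Adjoin $A_1,\dots,A_n$ in turn, by free products amalgamated over $A_1^0,\dots,A_n^0$. The resulting law $\tilde\tau$ has the prescribed marginals. It admits microstates, since this property is preserved by free products amalgamated over finite-dimensional algebras \cite{BDJ}. Lemma \ref{lem:ext}, monotonicity of $\orb$ and Lemma \ref{lem:upper} give
\[ i^*(\tilde\tau_t)=i^*(\tau_t^\rho),\qquad-\orb(\tau_t^\rho)\le-\orb(\tilde\tau_t)<\infty. \]
Thus $\tilde\tau_t$ is the required law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Every tracial von Neumann algebra embeds in a $\mathrm{II}_1$-factor. Part (1) is Theorem \ref{thm:main} with $X_i=p_i$. In part (2), laws of finite free entropy have no atoms, so the theorem applies. It remains to use $-\orb(x,y)=\chi(x)+\chi(y)-\chi(x,y)$.
\end{proof}

\end{document}
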